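\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\GG}{\mathbb G}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\La}{\Lambda}
\newcommand{\Si}{\Sigma}
\newcommand{\sw}{\mathsf s}
\newcommand{\ep}{\varepsilon}
\newcommand{\inv}{^{-1}}
\newcommand{\wh}{\widehat}
\newcommand{\Sym}{\mathrm{Sym}}

\begin{document}
\title[The freeness problem for automaton groups]{The freeness problem for automaton groups over a binary alphabet is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether the group generated by a finite invertible automaton is free. This settles the group case of a problem of Grigorchuk, Nekrashevych and Sushchanskii. The result holds already for bireversible automata over a binary alphabet. For the same automata, hyperbolicity of the group is undecidable as well.
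\end{abstract}
\maketitle

\section{Introduction}
Aleshin's automaton has three states and two letters, yet more than twenty years passed before M.~Vorobets and Y.~Vorobets proved that it generates a free group~\cite{VV}. Shortly before, Glasner and Mozes had obtained the first non-abelian free automaton groups from arithmetic lattices~\cite{GM}. Infinite families of examples over a binary alphabet followed in~\cite{VV2} and in the work of Steinberg, Vorobets and Vorobets~\cite{SVV}. Each of these proofs is tailored to the automata at hand. Whether freeness can be recognized by an algorithm was asked in 2000, for both semigroups and groups, by Grigorchuk, Nekrashevych and Sushchanskii~\cite[7.2~b)]{GNS}.

For semigroups and monoids the answer is negative. This was proved by D'Angeli, Rodaro and W\"achter, using alphabets of size $25$; they left the group case open~\cite{DRW2}. The same authors had earlier shown that one cannot decide whether some positive word in the states represents the identity~\cite{DRW1}. Effective sufficient conditions for non-freeness are given in~\cite{DR}. The conjugacy problem~\cite{SV} and the order problem~\cite{Gil,BM} are known to be undecidable for automaton groups.

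Very recently, Yang and Zhang proved that one cannot decide whether two integer matrices generate a free group or a group containing $\ZZ^2$~\cite{YZ}. Invertible integer matrices are computed by finite automata~\cite{BS}, so it follows that freeness is undecidable for the subgroup generated by \emph{some} of the states of an automaton. This does not answer the question of~\cite{GNS}. An automaton group is generated by \emph{all} the states, and in these examples the remaining states contribute a normal subgroup of translations. The difficulty is to make an automaton carry out a computation without the auxiliary states creating relations.

In this paper we show that the freeness problem for automaton groups is undecidable. From a word in a finitely presented group we construct a bireversible automaton over a binary alphabet. If the word is non-trivial, then the states freely generate a free group. If it is trivial, then the automaton group contains $F_2\times F_2$ (Theorem~\ref{main}). Thus virtual freeness and hyperbolicity are undecidable too, over any fixed alphabet with at least two letters. We also deduce that one cannot decide whether a cocompact lattice in a product of two trees acts faithfully on a given factor.

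Our method comes from~\cite{VV,SVV}. There, freeness is proved by showing that the dual group is transitive on the freely irreducible words following a given pattern of signs, by an induction in which the stabilizer of a suffix moves the first letter. We let the pattern record a \emph{colour} for each letter as well. The induction then succeeds whenever any two colours can be both told apart and made to interact, whereas two colours that never interact commute. We take the colours from a free automaton group, and arrange that a non-interacting pair exists exactly when the given word is trivial. A second induction of the same kind reduces the alphabet to two letters. That step also borrows from~\cite[Section~3]{SVV} the device of finding permutations of the states, and simpler automata, among quotients and powers of the dual generators.

The second section recalls dual automata and introduces switches, from which all our automata are assembled. The third section presents the automata themselves. The fourth section proves the transitivity and freeness results and derives the main theorem from them.

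\section{Automaton groups}
We fix here our conventions, which follow~\cite{SVV}. General references are~\cite{GNS,Nek}.

\subsection{Notation for words}
For a set $Q$, put $Q^\pm=Q\cup Q\inv$, and let $F(Q)$ be the free group on $Q$. The \emph{first} letter of a word is the leftmost one. Permutations of $Q$ act on the right. We identify a permutation $\alpha$ of $Q$ with the substitution $q^{\ep}\mapsto(q\alpha)^{\ep}$ on words over $Q^\pm$. The set $\{0,1\}$ is identified with $\ZZ/2$. If $A\subseteq Q$, then $|w|_A\in\ZZ/2$ is the parity of the number of letters of $w$ lying in $A^\pm$; this defines a homomorphism on $F(Q)$. We write $[u,v]=uvu\inv v\inv$.

\subsection{Mealy automata and the dual group}
An \emph{automaton} $\Ac$ consists of a finite set $Q$ of states, a finite alphabet $X$, an output function $(q,x)\mapsto q(x)\in X$ and a transition function $(q,x)\mapsto q_x\in Q$. All our automata are \emph{invertible}, meaning that each map $x\mapsto q(x)$ is a permutation. The rule $q(x\xi)=q(x)q_x(\xi)$ then defines a left action of $F(Q)$ on $X^*$. The resulting permutation group is the \emph{automaton group} $\GG(\Ac)$.

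Extend the transition function to words over $Q^\pm$ by
\[(q\inv)_x=\bigl(q_{q\inv(x)}\bigr)\inv,\qquad (uv)_x=u_{v(x)}v_x.\]
Then $w(x\xi)=w(x)w_x(\xi)$ for every word $w$. The maps $w\mapsto w_x$ are computed by the \emph{dual automaton}, which scans $w$ from right to left. One calls $\Ac$ \emph{bireversible} if each of them permutes $Q^\pm$. In that case they permute the words of each length. They generate the \emph{dual group} $\La(\Ac)$, which we let act on the right.

A word is \emph{active} if it moves some letter of $X$. The following criterion is from~\cite{VV,SVV}.

\begin{lemma}[Triviality criterion]\label{triviality}
Let $\Ac$ be bireversible. A word $w$ over $Q^\pm$ is trivial in $\GG(\Ac)$ if and only if its $\La(\Ac)$-orbit contains no active word.
\end{lemma}
\begin{proof}
By the formula $w(x\xi)=w(x)w_x(\xi)$, the word $w$ is trivial if and only if no active word can be reached from it by the maps $u\mapsto u_x$. These maps permute the finite set of words of the same length as $w$, so the words that can be reached form the whole orbit.
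\end{proof}

\subsection{Switches}
In the next definition, $Q$ is allowed to be infinite.

\begin{definition}[Switch]
A \emph{switch} on $Q$ is a triple $\sw=(A,\alpha_0,\alpha_1)$, where $A\subseteq Q$ and $\alpha_0,\alpha_1$ are commuting permutations of $Q$, of finite order, preserving $A$. We call $A$ the \emph{active set}. The \emph{transformations} $\sw_0,\sw_1$ of the switch act on words as follows. In the word $uq^{\ep}v$, the transformation $\sw_x$ replaces the letter $q^\ep$ by $(q\alpha_y)^\ep$, where
\begin{equation}\label{rule}
y=\begin{cases}x+|v|_A&\ep=1\\ x+|qv|_A&\ep=-1.\end{cases}
\end{equation}
This is done for all letters simultaneously.
\end{definition}

For example, both transformations of $(A,\alpha,\alpha)$ are equal to the substitution $\alpha$. From \eqref{rule} one reads off
\begin{equation}\label{product}
(uv)\sw_x=(u\sw_{x+|v|_A})(v\sw_x),\qquad (w\inv)\sw_x=(w\sw_{x+|w|_A})\inv.
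\end{equation}

\begin{lemma}\label{basic}
Let $\sw=(A,\alpha_0,\alpha_1)$ be a switch.
\begin{enumerate}
\item Let $\sw'=(A,\alpha_0',\alpha_1')$ be a switch with the same active set, such that the four permutations commute. Then the four transformations commute, and $\sw_x\sw'_x=(A,\alpha_0\alpha_0',\alpha_1\alpha_1')_x$. In particular, $\sw_0$ and $\sw_1$ commute, and $\sw_x^m=1$ if $\alpha_0^m=\alpha_1^m=1$.
\item The map $\sw_x$ permutes the freely irreducible words and is compatible with free reduction. Hence it acts on $F(Q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a given $x$, the index $y$ in \eqref{rule} depends only on the signs of the letters and on which positions carry letters of $A^\pm$. None of the transformations in (1) changes these data. So in a composite, the corresponding permutations are simply multiplied position by position, which gives (1).

By \eqref{product}, $\sw_x$ turns a factor $q^\ep q^{-\ep}$ into a factor of the same form, and deleting this factor does not affect what happens to the other letters. The same holds for $\sw_x\inv$, which is a positive power of $\sw_x$. This gives (2).
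\end{proof}

\begin{lemma}\label{prefix}
Let $\La$ be the group generated by the transformations of a family of switches on $Q$, and let $u,v$ be words.
\begin{enumerate}
\item For each $\lambda\in\La$, the orbit of $uv$ contains a word with prefix $u\lambda$.
\item The orbit of $uv\inv$ is $\{(u\lambda)(v\lambda)\inv\mid\lambda\in\La\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The generators have finite order, so every element of $\La$ is a product of generators. Let $\sw$ have active set $A$ and put $x'=x+|v|_A$. By \eqref{product},
\[(uv)\sw_{x'}=(u\sw_x)(v\sw_{x'}),\qquad (uv\inv)\sw_{x'}=(u\sw_x)(v\sw_x)\inv.\]
As $x\mapsto x'$ is a bijection, both statements follow by induction on the number of factors.
\end{proof}

\begin{definition}[Switchboard]
A \emph{switchboard} on a finite set $Q$ is a finite non-empty list $\Si$ of switches on $Q$, all of which satisfy $\alpha_0^5=\alpha_1^5=1$.
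\end{definition}

The exponent $5$ is chosen because Lemma~\ref{generators} needs one that is prime to $6$. We view $\Si$ as an automaton with state set $Q$ and alphabet $\Si\times\{0,1\}$ by putting, for $\sw=(A,\alpha_0,\alpha_1)$,
\[q(\sw,x)=(\sw,x+|q|_A),\qquad q_{(\sw,x)}=q\alpha_x.\]
Then $w_{(\sw,x)}=w\sw_x$. So this automaton is bireversible, and $\La(\Si)$ is generated by the transformations of its switches. A word $w$ is active if and only if $|w|_A=1$ for the active set $A$ of some switch. We call $\Si$ \emph{free} if the map $F(Q)\to\GG(\Si)$ is injective.

\section{The cast of characters}
Four constructions are needed. The \emph{standard switchboards} supply free groups with coloured generators. The \emph{encoder} stores an instance of the word problem in the orbits of its dual group, while remaining free. The \emph{detector} converts this information into the presence or absence of relations. The last construction replaces any switchboard by an automaton over a binary alphabet.

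\subsection{The standard switchboards}
Throughout, we use
\[L=\{1,\ldots,9\},\quad \tau=(1\,2\,3\,4\,5),\quad K_1=\{1,2,3,4,5\},\quad K_2=\{6\}.\]
Let $I$ be a non-empty set. We say that $(i,\ell)\in I\times L$, and also its inverse, has \emph{colour} $i$ and \emph{label} $\ell$. Erasing the labels in a word over $(I\times L)^\pm$ leaves a word over $I^\pm$, called the \emph{pattern} that it \emph{follows}. With a single colour, this is the notion of pattern in~\cite{SVV}.

For $J\subseteq I$ and $\sigma\in\Sym(L)$, let $\sigma^J$ be the permutation of $I\times L$ that applies $\sigma$ to the labels of the elements with colour in $J$ and fixes all other elements. We use two kinds of switches:
\begin{align*}
\mathsf r(J,\sigma)&=(\emptyset,\sigma^J,\sigma^J),&&\sigma\ \text{a $5$-cycle},\\
\mathsf k(J,K)&=(J\times K,1,\tau^J),&&K\in\{K_1,K_2\}.
\end{align*}
We call them \emph{relabellings} and \emph{couplings}, respectively. Their transformations preserve patterns. For finite $I$, the \emph{standard switchboard} $\Si_I$ on $I\times L$ consists of all relabellings and all couplings.

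\subsection{The encoder}\label{sec:encoder}
Let $\Gamma=\langle Y_0\mid R\rangle$ be a finite presentation and let $v_0\in F(Y_0)$. Adjoin two new letters to obtain $Y=Y_0\cup\{y_1,y_2\}$, and put
\[v_1=[v_0,y_1],\qquad v_2=[v_1,y_2].\]
Let $S$ be the disjoint union of $Y$, a set $\{e_r\mid r\in R\}$ and one further letter $e_*$. Define homomorphisms $g_1,g_2\colon F(S)\to F(Y)$ and $\chi\colon F(S)\to\ZZ/2$ by the table
\[\begin{array}{c|ccc}
 & y\in Y& e_r& e_*\\ \hline
g_1& y&1&1\\
g_2& y&r&v_2\\
\chi&0&0&1
\end{array}\]
The first two rows give the generators of Mihailova's fibre product~\cite{Mih}. The next lemma combines her construction with a central extension, in the spirit of Gordon's undecidability results for second homology~\cite{Gor}. A related use of fibre products appears in~\cite{DoR}.

\begin{lemma}\label{mihailova}
There exists $f\in F(S)$ with $g_1(f)=g_2(f)=1$ and $\chi(f)=1$ if and only if $v_0=1$ in $\Gamma$.
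\end{lemma}
\begin{proof}
If $v_0=1$ in $\Gamma$, then in $F(Y)$ we can write $v_2=\prod_j h_jr_j^{\ep_j}h_j\inv$, with $h_j\in F(Y)$ and $r_j\in R$. The element $f=e_*\inv\prod_jh_je_{r_j}^{\ep_j}h_j\inv$ is as required.

If $v_0\neq1$ in $\Gamma$, then $v_1$ has infinite order in $\Gamma*\langle y_1\rangle$. Let $\zeta$ have order two. The assignment $v_1\mapsto v_1\zeta$, $\zeta\mapsto\zeta$ defines an automorphism of the subgroup $\langle v_1\rangle\times\langle\zeta\rangle$ of $(\Gamma*\langle y_1\rangle)\times\langle\zeta\rangle$. Let $H$ be the corresponding HNN extension, with stable letter $y_2$. In $H$, the element $\zeta$ is central and $v_2=\zeta$. Moreover $\zeta\neq1$, since the base group embeds in an HNN extension~\cite[Chapter~IV]{LS}. It follows that
\[g_2(f)=g_1(f)\zeta^{\chi(f)}\quad\text{in }H\]
for all $f\in F(S)$, because the two sides are homomorphisms that agree on $S$. Hence $g_1(f)=g_2(f)=1$ forces $\chi(f)=0$.
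\end{proof}

Let $C$ be the finite set of triples $(e,u_1,u_2)$, where $e\in S$ and $u_i$ is a word over $(Y\times L)^\pm$ whose pattern is the freely irreducible word representing $g_i(e)$. Put $D=C\times L$. Each switch $\sw=(A,\alpha_0,\alpha_1)$ of $\Si_Y$ induces, for $i=1,2$, a switch $\sw^{(i)}$ on $D$. Its active set consists of the elements $(e,u_1,u_2,\ell)$ with $|u_i|_A=1$. Its permutation with index $x$ replaces $u_i$ by $u_i\sw_x$ and keeps the other three coordinates. These two permutations preserve the active set. By Lemma~\ref{basic}, they commute and have trivial fifth powers.

The \emph{encoder} is the switchboard $\Delta$ on $D$ consisting of the switches of $\Si_C$ together with all the $\sw^{(i)}$. It comes with the homomorphism $\omega\colon F(D)\to\ZZ/2$ given by
\[\omega(e,u_1,u_2,\ell)=\chi(e)+|u_1|_{Y\times K_2}+|u_2|_{Y\times K_2}.\]

\subsection{The detector}\label{sec:detector}
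In this subsection, $\Delta$ may be any switchboard on a finite set $D$, and $\omega\colon F(D)\to\ZZ/2$ may be any homomorphism.

\begin{definition}
An element $h\in F(D)$ is \emph{stubborn} if $\omega(h\lambda)=1$ for every $\lambda\in\La(\Delta)$.
\end{definition}

Let $U=\{0,1\}\times\ZZ/5$. Two elements $(k,r)$ and $(k',r')$ of $U$ are \emph{linked} if $k=k'$ or $r=r'$. Put $T=U\times L$. For $k=0,1$, let $\iota_k$ be the permutation of $T$ that sends $(k,r,\ell)$ to $(k,r+1,\ell)$ and fixes each $(k+1,r,\ell)$. We extend permutations of $D$, or of $T$, to $Q=D\sqcup T$ by the identity. The \emph{detector} $\Si(\Delta,\omega)$ is the switchboard on $Q$ with the following switches:
\begin{enumerate}
\item[(S1)] the switches of $\Delta$;
\item[(S2)] $(A,1,\tau^U)$, for the active set $A$ of each switch of $\Delta$;
\item[(S3)] $(A_\omega,\iota_0,\iota_1)$, where $A_\omega=\{d\in D\mid\omega(d)=1\}$;
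\item[(S4)] all relabellings $\mathsf r(J,\sigma)$ with $J\subseteq U$;
\item[(S5)] the couplings $\mathsf k(J,K)$ for which $J\subseteq U$ is a singleton or a linked pair.
\end{enumerate}

Let $N$ be the kernel of the retraction $F(Q)\to F(D)$ that kills $T$. It is freely generated by the elements $h\inv th$ with $h\in F(D)$ and $t\in T$. We shall identify $N$ with $F(I\times L)$, where $I=F(D)\times U$, by giving the generator $h\inv(k,r,\ell)h$ the colour $(h,k,r)$ and the label $\ell$. A permutation of $I$ acts on $N$ by changing colours and keeping labels.

\begin{lemma}\label{actiononN}
The subgroup $N$ is invariant under the dual group of the detector. According to the type of the switch $\sw$, the transformation $\sw_x$ acts on $N$ as:
\begin{enumerate}
\item[(S1)] the permutation $(h,k,r)\mapsto(h\sw_x,k,r)$ of $I$;
\item[(S2)] the substitution $\tau^J$, where $J=\{(h,k,r)\mid x+|h|_A=1\}$;
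\item[(S3)] the permutation of $I$ that sends $(h,k,r)$ to $(h,k,r+1)$ if $k=x+\omega(h)$, and fixes it otherwise;
\item[(S4)] the substitution $\sigma^{F(D)\times J}$;
\item[(S5)] the transformation $\mathsf k(F(D)\times J,K)_x$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the first four cases the active set $A$ is contained in $D$, so $|w|_A=0$ for $w\in N$. By \eqref{product}, the restriction of $\sw_x$ to $N$ is then a homomorphism, and
\[(h\inv th)\sw_x=(h\sw_x)\inv\,(t\alpha_{x+|h|_A})\,(h\sw_x).\]
This gives the first four descriptions. In the last case, the letters of $D$ are fixed and lie outside the active set. So in a product of words $h\inv t^\ep h$, the conjugators are unchanged and make no contribution to \eqref{rule}.
\end{proof}

\subsection{An automaton over a binary alphabet}\label{sec:binary}
Let $\Si$ be any switchboard on a finite set $Q$. Adding copies of the trivial switch $(\emptyset,1,1)$ changes neither the dual group nor the active words, and hence does not change $\GG(\Si)$. So we may write $\Si$ as a list
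\[\sw^j=(A_j,\alpha_{j,0},\alpha_{j,1}),\qquad j\in\ZZ/p,\]
where $p\geq7$ is prime and $\sw^0$ is trivial. Let
\[Z=\{a_j,b_j,c_j\mid j\in\ZZ/p\}\cup\{d_1,d_2\}.\]
We call $z$ the \emph{phase} of $(z,q)\in Z\times Q$, and we let $\Sym(Z)$ act on $Z\times Q$ through the phase. Consider the permutations
\begin{gather*}
\beta=\prod_j(a_j\,b_j),\qquad \gamma=\prod_j(a_j\,c_j),\qquad \eta=(c_0\,d_1\,d_2),\\
\theta=(a_0\,a_1\cdots a_{p-1})(b_0\,b_1\cdots b_{p-1}).
\end{gather*}
Put $\wh A=\bigcup_j\{c_j\}\times A_j$. Let $\wh\alpha_x$ send each $(c_j,q)$ to $(c_j,q\alpha_{j,x})$ and fix the other elements of $Z\times Q$. Since $\sw^0$ is trivial, the permutations $\wh\alpha_0,\wh\alpha_1,\theta,\eta,\beta$ commute with one another and preserve $\wh A$. We therefore have switches
\[\mathsf m=(\wh A,\wh\alpha_0,\wh\alpha_1),\qquad \mathsf t=(\wh A,1,\beta),\qquad \mathsf f=(\wh A,\wh\alpha_0\theta\eta,\wh\alpha_1\theta\eta\beta).\]

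Define an automaton $\Bc=\Bc(\Si)$, with state set $Z\times Q$ and alphabet $\{0,1\}$, by
\[(z,q)(x)=x+|(z,q)|_{\wh A},\qquad (z,q)_x=(z,q)\,\wh\alpha_x\theta\eta\beta^x\gamma.\]
Comparing with \eqref{rule}, we get $w_x=w\mathsf f_x\gamma$ for every word $w$. In particular, $\Bc$ is bireversible.

\begin{lemma}\label{generators}
The group $\La(\Bc)$ is generated by $\mathsf m_0,\mathsf m_1,\mathsf t_0,\mathsf t_1$ and $\Sym(Z)$.
\end{lemma}
\begin{proof}
Write $\La=\La(\Bc)=\langle\mathsf f_0\gamma,\mathsf f_1\gamma\rangle$. By Lemma~\ref{basic}, the transformations $\mathsf m_0,\mathsf m_1,\mathsf t_0,\mathsf t_1,\theta,\eta,\beta$ commute, and
\begin{equation}\label{factor}
\mathsf f_x=\mathsf m_x\,\theta\,\eta\,\mathsf t_x.
\end{equation}
The orders of the four factors divide $5$, $p$, $3$ and $2$, respectively. In view of \eqref{factor}, it suffices to show that the listed elements belong to $\La$.

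By \eqref{rule}, the composite $\mathsf t_1\mathsf t_0$ applies $\beta$ to each letter exactly once. Hence $\La$ contains
\[(\mathsf f_1\gamma)(\mathsf f_0\gamma)\inv=\mathsf m_1\mathsf m_0\inv\beta,\]
and so it contains the fifth power of this element, which is $\beta$. It then contains $(\mathsf f_0\gamma)\inv\beta(\mathsf f_0\gamma)=\gamma\beta\gamma$, and also $\beta(\gamma\beta\gamma)\beta=\gamma$. Thus $\mathsf f_x\in\La$. Each factor in \eqref{factor} is a power of $\mathsf f_x$, because the factors commute and have pairwise coprime orders. So $\mathsf m_x,\mathsf t_x,\theta,\eta\in\La$.

Finally, $\langle\theta,\beta,\gamma\rangle$ fixes $d_1,d_2$ and is transitive on the remaining phases. Conjugating $\eta$, we obtain all the $3$-cycles $(z\,d_1\,d_2)$, and these generate the alternating group on $Z$. Since $\beta$ is odd, $\Sym(Z)\leq\La$.
\end{proof}

\section{Freeness and undecidability results}
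We now determine when the automata of the previous section generate free groups, taking them in the order in which they were introduced.

\subsection{Transitivity on coloured patterns}
The next proposition follows the inductive scheme of~\cite[Section~4]{SVV}. Having nine labels lets us replace the case analysis there by a count: each orbit of the stabilizer of a suffix contains more than half of the labels.

\begin{proposition}\label{transitive}
Let $I$ be a non-empty set, possibly infinite. Let $\La$ be generated by the transformations of a family of relabellings and couplings on $I\times L$. Assume that the family contains:
\begin{enumerate}
\item[(T1)] $\mathsf r(I,\sigma)$ for every $5$-cycle $\sigma$;
\item[(T2)] for any distinct $i,j\in I$, some $\mathsf r(J,\tau)$ with $J$ containing exactly one of $i,j$;
\item[(T3)] for any $i,j\in I$, possibly equal, both $\mathsf k(J,K_1)$ and $\mathsf k(J,K_2)$ for some $J$ containing $i$ and $j$.
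\end{enumerate}
Then any two freely irreducible words following the same pattern lie in the same $\La$-orbit.
\end{proposition}
\begin{proof}
We induct on the length $n$ of the pattern. The $5$-cycles generate the alternating group on $L$. So by (T1), $\La$ contains $\sigma^I$ for every even permutation $\sigma$. This settles the case $n\leq1$.

Let $n\geq2$. For a freely irreducible word $w$ of length $n$, let $\nu(w)$ be the number of words in $w\La$ having the same last $n-1$ letters as $w$. Elements of $\La$ are bijections preserving common suffixes, so $\nu$ is constant on orbits. We claim that $\nu(w)\geq5$.

Granting the claim, let $w,w'$ be freely irreducible words of length $n$ following the same pattern. By induction, we may move $w'$ within its orbit so that it has the same last $n-1$ letters as $w$. Only nine words follow this pattern and have this suffix. Each of the two orbits contains at least five of them, so the orbits coincide.

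To prove the claim, apply the induction hypothesis to the \emph{first} $n-1$ letters of $w$. By Lemma~\ref{prefix}(1), we may assume that:
\begin{itemize}
\item the first letter has label $1$;
\item if $n\geq3$, the second letter has label $6$;
\item the letters in positions $3,\ldots,n-1$ have label $7$ if they are positive, and label $8$ if they are negative.
\end{itemize}
Indeed, these labels make the prefix freely irreducible, whatever its pattern.

We next arrange that the label of the first letter occurs nowhere else in the word. This already holds unless the last letter has label $1$, so suppose that it does.

Let $n\geq3$. By (T3), we may apply $\mathsf k(J,K_2)_0$, where $J$ contains the colours of the first two letters. The second letter is the only one in the active set or its inverse. Hence the first label becomes $2$, and no other label changes.

Let $n=2$, so that $w=(i,1)^{\ep}(j,1)^{\ep'}$. If $i\neq j$, then the relabelling from (T2) changes exactly one of the two labels. If $i=j$, then $\ep=\ep'$ by free irreducibility, and we apply $\mathsf k(J,K_1)_0$ with $i\in J$. Since $(i,1)$ is in the active set, the indices \eqref{rule} of the two letters differ. Again exactly one label changes.

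In every case we have reached a word whose last $n-1$ letters use at most four labels, none of which is the label of the first letter. The even permutations of the remaining labels, of which there are at least five, fix this suffix and move the first label to any of them. Thus $\nu(w)\geq5$.
\end{proof}

\begin{corollary}\label{onesix}
Under the hypotheses of Proposition~\ref{transitive}, the orbit of a non-empty freely irreducible word contains a word in which the label $6$ does not occur, and a word in which it occurs exactly once. In particular, each standard switchboard is free.
\end{corollary}
\begin{proof}
Label the positive letters of the pattern by $7$ and the negative ones by $8$. This gives a freely irreducible word, which remains so if one label is changed to $6$. For $\Si_I$, the latter word is active because of the switch $\mathsf k(I,K_2)$, so Lemma~\ref{triviality} applies.
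\end{proof}

\subsection{Stubborn elements of the encoder}
Let $\Gamma$, $v_0$, $\Delta$ and $\omega$ be as in Section~\ref{sec:encoder}.

\begin{proposition}\label{encoder}
The encoder $\Delta$ is free. It has a stubborn element if and only if $v_0=1$ in $\Gamma$.
\end{proposition}
\begin{proof}
The encoder contains the free switchboard $\Si_C$. Adding switches can only enlarge the orbits and the set of active words, so $\Delta$ is free by Lemma~\ref{triviality}.

Define homomorphisms $\pi\colon F(D)\to F(S)$ and $\wh g_1,\wh g_2\colon F(D)\to F(Y\times L)$ by
\[\pi(e,u_1,u_2,\ell)=e,\qquad \wh g_i(e,u_1,u_2,\ell)=u_i.\]
Erasing labels takes $\wh g_i(h)$ to $g_i(\pi(h))$, and
\begin{equation}\label{omega}
\omega(h)=\chi(\pi(h))+|\wh g_1(h)|_{Y\times K_2}+|\wh g_2(h)|_{Y\times K_2}.
\end{equation}
For each switch $\sw$ of $\Si_Y$, we have $\wh g_i(h\sw^{(i)}_x)=\wh g_i(h)\sw_x$. This holds for $h\in D$ by definition, and it extends to inverses and products by \eqref{product}. The generators of $\La(\Delta)$ that are not of the form $\sw^{(i)}_x$ leave $\wh g_i(h)$ unchanged, and all generators leave $\pi(h)$ unchanged. So as $h$ runs through a $\La(\Delta)$-orbit, $\pi(h)$ stays constant, while $(\wh g_1(h),\wh g_2(h))$ runs through a product of two $\La(\Si_Y)$-orbits.

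Suppose that $h$ is stubborn. If $\wh g_i(h)\neq1$, then Corollary~\ref{onesix} lets us change the corresponding term of \eqref{omega} while keeping the other two, which is impossible. So $\wh g_1(h)=\wh g_2(h)=1$. Then $f=\pi(h)$ satisfies $g_1(f)=g_2(f)=1$ and $\chi(f)=1$. By Lemma~\ref{mihailova}, $v_0=1$ in $\Gamma$.

Conversely, let $v_0=1$ in $\Gamma$, and take $f$ as in Lemma~\ref{mihailova}. Form $h$ by substituting for each $e\in S$ in $f$ the element $(e,u_1,u_2,1)$ in which all labels of $u_1,u_2$ are $1$. Then $\wh g_i(h)$ is the image of $g_i(f)=1$ under $y\mapsto(y,1)$, so it is trivial. The last two terms of \eqref{omega} therefore vanish on the whole orbit of $h$, and $h$ is stubborn.
\end{proof}

\subsection{Freeness for the detector}
We come to the central step, in which a property of the orbits of one dual group decides the freeness of another automaton.

\begin{proposition}\label{detector}
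Let $\Delta$ be a free switchboard on $D$, let $\omega\colon F(D)\to\ZZ/2$ be a homomorphism and let $\Si=\Si(\Delta,\omega)$.
\begin{enumerate}
\item If there is no stubborn element, then $\Si$ is free.
\item If there is a stubborn element, then $\GG(\Si)$ contains $F_9\times F_9$.
\end{enumerate}
\end{proposition}
\begin{proof}
We keep the notation of Section~\ref{sec:detector}, and use Lemma~\ref{actiononN} throughout.

(1) Let $1\neq w\in F(Q)$. We must find an active element in the orbit of $w$. Suppose first that $w\notin N$. The retraction onto $F(D)$ commutes with the transformations of type (S1), and it preserves $|\cdot|_A$ for $A\subseteq D$. Since $\Delta$ is free, these transformations take the image of $w$ to an active element. They therefore do the same for $w$.

Now suppose that $w\in N=F(I\times L)$. Let $\Pi$ be the group of permutations of $I$ generated by the transformations of types (S1) and (S3). The transformations of types (S2), (S4) and (S5) act on $N$ as those of certain relabellings and couplings on $I\times L$. Conjugation by $\psi\in\Pi$ turns the transformations of $\mathsf r(J,\sigma)$ and $\mathsf k(J,K)$ into those of $\mathsf r(J\psi,\sigma)$ and $\mathsf k(J\psi,K)$. In this way we get a $\Pi$-invariant family of relabellings and couplings, all of whose transformations are induced by elements of $\La(\Si)$.

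We check the hypotheses of Proposition~\ref{transitive} for this family. Condition (T1) comes from (S4) with $J=U$. For the other two, let $i=(h,k,r)$ and $j=(h',k',r')$ be colours. By invariance, we are free to replace the pair $i,j$ by its image under any element of $\Pi$.

For (T2), assume $i\neq j$. If $(k,r)\neq(k',r')$, we use (S4) with $J=\{(k,r)\}$. Otherwise $h{h'}\inv\neq1$, so its $\La(\Delta)$-orbit contains an active element. By Lemma~\ref{prefix}(2), there is $\lambda\in\La(\Delta)$ such that $|h\lambda|_A\neq|h'\lambda|_A$ for the active set $A$ of some switch of $\Delta$. Using (S1), replace $h,h'$ by $h\lambda,h'\lambda$. Then (S2) provides the required relabelling.

For (T3), it suffices by (S5) to make $(k,r)$ and $(k',r')$ linked. So we may assume that $k=0$ and $k'=1$. As $h{h'}\inv$ is not stubborn, Lemma~\ref{prefix}(2) and (S1) let us assume that $\omega(h)=\omega(h')$. The transformation of type (S3) with $x=\omega(h)$ then adds $1$ to $r$ and fixes $j$. A suitable power of it makes $r=r'$.

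By Corollary~\ref{onesix}, the orbit of $w$ contains a word over $(I\times L)^\pm$ with exactly one letter of label $6$, say of colour $(h,k,r)$. As an element of $F(Q)$, it is active because of the switch $\mathsf k(\{(k,r)\},K_2)$ of type (S5). This proves (1).

(2) Call a pair of colours \emph{hostile} if it has the form $(h,0,r),(h',1,r')$, with $r\neq r'$ and $h{h'}\inv$ stubborn. By assumption, hostile pairs exist.

Transformations of type (S1) preserve hostility by Lemma~\ref{prefix}(2). So do those of type (S3). Indeed, a hostile pair has $\omega(h')=\omega(h)+1$, so the conditions $0=x+\omega(h)$ and $1=x+\omega(h')$ are equivalent. Thus $r$ and $r'$ are either both increased by $1$ or both left alone.

Let $W\subseteq N$ be the set of commutators $[q,q']$, where $q,q'\in I\times L$ have arbitrary labels and their colours form a hostile pair. We claim that $W$ is $\La(\Si)$-invariant. The transformations of types (S1)--(S4) act on $N$ by permuting the basis $I\times L$, and they preserve hostility of colours. So they preserve $W$.

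Consider then a coupling of type (S5). Since $(0,r)$ and $(1,r')$ are not linked, at least one of $q,q'$ has its colour outside $F(D)\times J$. That letter is fixed and lies outside the active set. In $qq'q\inv{q'}\inv$, it is all that separates the two occurrences of the other letter. These occurrences have opposite signs, so by \eqref{rule} they receive the same permutation. The result is again a commutator of two letters with the same colours as before. This proves the claim.

A commutator is never active, so by Lemma~\ref{triviality} every element of $W$ is trivial in $\GG(\Si)$. For a colour $i$, let $H_i$ be the subgroup of $\GG(\Si)$ generated by $\{i\}\times L$. We have shown that $H_i$ and $H_j$ commute elementwise when $i,j$ is a hostile pair.

If $i=(h,k,r)$, then $H_i$ is conjugate to the subgroup generated by the states in $\{(k,r)\}\times L$. On words in these states, the switches (S4) and (S5) with $J=\{(k,r)\}$ satisfy (T1)--(T3) for a single colour. By Corollary~\ref{onesix}, each non-empty freely irreducible word in these states has an active word in its orbit. So $H_i\cong F_9$, and likewise $H_j\cong F_9$. Their intersection is central in each, and hence trivial. They therefore generate $F_9\times F_9$.
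\end{proof}

\subsection{Free products over a binary alphabet}
Let $\Si$ be any switchboard on $Q$, and let $\Bc=\Bc(\Si)$ be as in Section~\ref{sec:binary}. Write $\La=\La(\Bc)$. By Lemma~\ref{generators}, this group is generated by the transformations of a family of switches, so Lemma~\ref{prefix} applies to it.

For a word $u$ over $Q^\pm$ and $z\in Z$, let $u[z]$ be the word obtained by giving each letter the phase $z$. A non-empty word over $(Z\times Q)^\pm$ factors uniquely as
\begin{equation}\label{blocks}
w=u_1[z_1]\,u_2[z_2]\cdots u_n[z_n],
\end{equation}
with each $u_i$ non-empty and $z_i\neq z_{i+1}$. We call the factors the \emph{blocks} of $w$. We say that $w$ is \emph{essential} if each $u_i$ is non-trivial in $\GG(\Si)$.

\begin{lemma}\label{blocklemma}
Let $w$ be as in \eqref{blocks} and let $\lambda\in\La$.
\begin{enumerate}
\item The factorization of $w\lambda$ into blocks has the form $u_1'[z_1']\cdots u_n'[z_n']$, with $u_i'\in u_i\La(\Si)$. In particular, $\La$ preserves essential words.
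\item Let $n\geq2$, and fix $\lambda$ and the last $n-1$ blocks. Then $z_1\mapsto z_1'$ is a bijection $Z\setminus\{z_2\}\to Z\setminus\{z_2'\}$ that does not depend on $u_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both statements pass to products, so it is enough to consider the generators in Lemma~\ref{generators}, which have finite order. For $\Sym(Z)$ they are clear. The transformation $\mathsf m_x$ keeps all phases. It applies $\sw^j_0$ or $\sw^j_1$ to $u_i$ if $z_i=c_j$, and it fixes the other blocks.

The transformation $\mathsf t_x$ changes only phases of the form $a_j$ or $b_j$, and blocks with these phases have no letters in $\wh A^\pm$. Let $v_i$ be the suffix of $w$ following the $i$th block, and put $y=x+|v_i|_{\wh A}$. Then $\mathsf t_x$ acts as $\beta^y$ on both the $i$th block and the $(i+1)$st block. Indeed, for each of these blocks, either its phase is fixed by $\beta$, or the index \eqref{rule} equals $y$ throughout it. So adjacent phases remain distinct, which proves (1). Taking $i=1$ proves (2).
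\end{proof}

\begin{lemma}\label{activate}
Suppose that an essential word has exactly one block with phase in $\{c_0,\ldots,c_{p-1}\}$. Then some element of $\La$ turns this block into a block $u[c_j]$ with $|u[c_j]|_{\wh A}=1$, and leaves the other blocks unchanged.
\end{lemma}
\begin{proof}
The other blocks are fixed by the permutations of $c_0,\ldots,c_{p-1}$ and by $\mathsf m_0,\mathsf m_1$, and they have no letters in $\wh A^\pm$. Moving the given block to the phase $c_j$ and applying $\mathsf m_x$ has the effect of applying $\sw^j_x$ to its underlying word over $Q^\pm$. By Lemma~\ref{triviality}, a sequence of such steps produces a word $u$ with $|u|_{A_j}=1$ for some $j$. Finally, move the block to this phase $c_j$.
\end{proof}

We now repeat the argument of Proposition~\ref{transitive}, with blocks in place of letters and phases in place of labels.

\begin{lemma}\label{phases}
Let $w$ be an essential word with $n$ blocks. Then every sequence of $n$ phases in which adjacent terms are distinct is the sequence of phases of the blocks of some word in $w\La$.
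\end{lemma}
\begin{proof}
For $n=1$, use $\Sym(Z)$. Let $n\geq2$, assume the result for $n-1$, and write $w=u_1[z_1]v$ in the notation of \eqref{blocks}. By Lemma~\ref{blocklemma}(2), the stabilizer of $v$ in $\La$ acts on the set $Z\setminus\{z_2\}$ of possible first phases. Let $\nu(w)$ be the size of the orbit of $z_1$ under this action. Any $\lambda\in\La$ conjugates this action to the corresponding action for $v\lambda$, by way of the bijection in Lemma~\ref{blocklemma}(2). So $\nu$ is constant on $\La$-orbits.

It suffices to show that $\nu(w)>|Z|/2$ for all essential words with $n$ blocks. For then each of the above actions is transitive. We can thus prescribe the last $n-1$ phases by induction, and afterwards prescribe the first phase using the stabilizer of the resulting suffix.

By induction and Lemma~\ref{prefix}(1), we may assume that $z_1=a_0$ and, if $n\geq3$, that $z_2=c_0$ and $z_3,\ldots,z_{n-1}\in\{d_1,d_2\}$. If $z_n\neq a_0$, then the first phase occurs in no other block. If $z_n=a_0$, then $n\geq3$, and Lemma~\ref{activate} applies to the second block. Having used it, apply $\mathsf t_0$. The first phase becomes $b_0$, while the last remains $a_0$.

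In both cases we reach a word whose last $n-1$ blocks use at most four phases, none of which is the first phase. Permuting the remaining phases gives $\nu(w)\geq|Z|-4>|Z|/2$.
\end{proof}

\begin{proposition}\label{freeproduct}
The assignment sending $(z,q)$ to the element $q$ of the $z$th factor defines an isomorphism from $\GG(\Bc(\Si))$ onto the free product of copies of $\GG(\Si)$ indexed by $Z$.
\end{proposition}
\begin{proof}
Let $u$ be a non-empty word that is trivial in $\GG(\Si)$. By Lemma~\ref{blocklemma}, each word in the orbit of $u[z]$ has the form $u'[z']$ with $u'\in u\La(\Si)$. Its parity $|u'[z']|_{\wh A}$ is either $0$ or one of the $|u'|_{A_j}$, and the latter all vanish. So $u[z]$ is trivial in $\GG(\Bc)$. Thus the free product maps onto $\GG(\Bc)$ in the natural way.

A non-trivial element of the free product is represented by an essential word. By Lemma~\ref{phases}, its orbit contains a word with phases $c_0,d_1,d_2,d_1,\ldots$. By Lemma~\ref{activate}, the orbit then contains an active word. Hence the map is injective.
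\end{proof}

\subsection{The freeness problem}
Putting the pieces together, we obtain our main result.

\begin{theorem}\label{main}
There is an algorithm which, given a finite presentation of a group $\Gamma$ and a word $v_0$ in its generators and their inverses, constructs a bireversible automaton $\Bc$ over a binary alphabet such that:
\begin{enumerate}
\item if $v_0\neq1$ in $\Gamma$, then the states of $\Bc$ freely generate a free group;
\item if $v_0=1$ in $\Gamma$, then $\GG(\Bc)$ contains $F_2\times F_2$.
\end{enumerate}
Consequently, it is undecidable whether a bireversible automaton over a binary alphabet generates a free group. It is also undecidable whether its states form a free basis.
\end{theorem}
\begin{proof}
Form the encoder $\Delta$ with its homomorphism $\omega$, and let $\Bc=\Bc(\Si(\Delta,\omega))$. All three constructions are effective. Statements (1) and (2) follow from Propositions~\ref{encoder}, \ref{detector} and~\ref{freeproduct}. A free group does not contain $F_2\times F_2$. By the Novikov--Boone theorem~\cite[Chapter~12]{Rot}, we may choose $\Gamma$ with undecidable word problem, and the last two statements follow.
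\end{proof}

\begin{corollary}
Fix an alphabet $X$ with at least two letters. Let $P$ be a property possessed by all finitely generated free groups and by no group containing $F_2\times F_2$. Then it is undecidable whether the group generated by a bireversible automaton over $X$ has $P$. This applies, in particular, to being virtually free and to being word hyperbolic.
\end{corollary}
\begin{proof}
Enlarge the alphabet of $\Bc$ by letters $x$ with $q(x)=x$ and $q_x=q$ for all states $q$. This preserves bireversibility, the dual group and the active words. By Lemma~\ref{triviality}, it preserves the automaton group, so Theorem~\ref{main} applies.
\end{proof}

\subsection{Lattices in products of trees}
To a bireversible automaton $\Ac$ with state set $Q$ and alphabet $X$, one associates the group
\[\Gamma_{\Ac}=\langle Q,X\mid qx=q(x)q_x\ \text{for}\ q\in Q,\ x\in X\rangle.\]
We use the following facts from~\cite{GM,BK}. The groups $F(X)$ and $F(Q)$ embed in $\Gamma_\Ac$, and each element of $\Gamma_\Ac$ is uniquely a product $\xi w$ with $\xi\in F(X)$ and $w\in F(Q)$. The group $\Gamma_\Ac$ acts freely and vertex-transitively on a product $T_Q\times T_X$ of regular trees of degrees $2|Q|$ and $2|X|$, preserving the factors. The vertex set of $T_X$ is $\Gamma_\Ac/F(Q)$.

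\begin{corollary}
It is undecidable, given a bireversible automaton $\Ac$ over a binary alphabet, whether the lattice $\Gamma_\Ac$ acts faithfully on the $4$-regular tree $T_X$.
\end{corollary}
\begin{proof}
The kernel of the action is the largest normal subgroup of $\Gamma_\Ac$ contained in $F(Q)$. As observed in~\cite{BK}, this is the kernel $M$ of $F(Q)\to\GG(\Ac)$; we recall the argument. For $w\in M$ and $x\in X$, we have $x\inv wx=w_x$. The map $w\mapsto w_x$ permutes $M$ by Lemma~\ref{triviality}, so $M$ is normal in $\Gamma_\Ac$. Conversely, let $w$ lie in a normal subgroup of $\Gamma_\Ac$ contained in $F(Q)$, and let $\xi\in X^*$. Then the product $w\xi$ lies in both $\xi F(Q)$ and $w(\xi)F(Q)$, so $w(\xi)=\xi$. Hence $w\in M$.

The action is therefore faithful exactly when the states form a free basis of $\GG(\Ac)$, which is undecidable by Theorem~\ref{main}.
\end{proof}

\end{document}
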